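\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Energy layers and growth of tilting modules]
{Energy Layers and Quasi-Polynomial Growth\\ of Tilting Modules over $SL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper studies the size of the indecomposable tilting modules $T(a,b)$ of $SL_3$ in odd characteristic $p$. It is proved that $\dim T(a,b)\le p^{Cr^3}$ whenever $a+b\le p^r$, where $C$ is an absolute constant. Minimal tilting complexes are measured against ``energy layers'', which resemble the Loewy layers of the divided power algebra, and a ``doubling'' method is introduced to reach the modules along the walls of the dominant chamber. As a consequence, the decomposition numbers of symmetric groups labelled by partitions with at most three parts grow at most quasi-polynomially. Thus the exponential growth predicted by the billiards conjecture of Lusztig and Williamson does not occur.
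\end{abstract}

\maketitle

\section{Introduction}

\noindent{\it 1.1.} Tilting modules of a reductive group in characteristic $p>0$ have been studied since the early 90s (see Ringel \cite{Ri}, Donkin \cite{Do}). For quantum groups at roots of unity in characteristic zero, their characters were found by Soergel \cite{So}. In the modular case they are expressed through the $p$-canonical basis (Achar--Makisumi--Riche--Williamson \cite{AMRW}, Riche--Williamson \cite{RW}), but this expression says little about their size. For $SL_2$, Donkin's tensor product formula determines all the characters, and the dimensions grow polynomially with the highest weight. For $SL_3$, the same formula leaves out two infinite strips along the walls of the dominant chamber. Initial parts of these strips were computed by J.~G.~Jensen \cite{Je1} and Parker \cite{Pa}.

\medskip
\noindent{\it 1.2.} Lusztig and Williamson \cite{LW} proposed that the ``second generation'' characters in these strips are governed by a system of billiards bouncing in alcoves. They drew attention to a consequence of their conjecture for symmetric groups, which we state in a weak form.

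\begin{conj}[\cite{LW}]\label{conj}
Fix a prime $p\ge3$. The decomposition numbers $[S^\mu:D^\lambda]$ of partitions with at most three parts grow exponentially with the weight. That is, there is $c>1$ such that, for infinitely many $w$, one of these numbers in a block of weight $w$ exceeds $c^w$.
\end{conj}

The link with $SL_3$ is due to Donkin and Erdmann.

\begin{theorem}[\cite{Do,Er}]\label{DE}
Let $\lambda,\mu$ be partitions of $d$ with at most three parts, with $\lambda$ $p$-regular. Then $[S^\mu:D^\lambda]$ is the multiplicity of $\nabla(\mu)$ in a good filtration of the tilting module $T(\lambda)$ of $GL_3$.
\end{theorem}

Further computations led L.~T.~Jensen \cite{Je2} to correct the billiards rule. Finite computations, however, cannot decide the rate of growth, and we know of no earlier upper bound along the walls that is better than exponential. So it is natural to ask how fast $\dim T(\lambda)$ really grows.

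\medskip
\noindent{\it 1.3.} In this paper we prove that, with an absolute constant $C$,
\[
\dim T(a,b)\le p^{Cr^3}\qquad\text{whenever } p\ge3,\ r\ge1,\ a+b\le p^r
\]
(Theorem \ref{main}). For fixed $p$ the bound has the form $\exp\bigl(O(\log^3(a+b+2))\bigr)$. Hence Conjecture \ref{conj} is false for every odd prime (Corollary \ref{sym}).

Our test objects resemble the layers in the work of Gu and Hu \cite{GH} on the quantum divided power algebra. They write the exponent of a monomial as $\ell\kappa+\gamma$ and filter by the {\it energy degree} $|\kappa|$. Each layer then consists of copies of one restricted simple module, indexed by the $\kappa$'s, so that a count in degree $s$ reduces to counts in degree at most $s/\ell$. In characteristic $p$, where such filtrations go back to Doty \cite{Dt}, the layers have the form $L(\gamma)\otimes\Delta(e,0)^{[1]}$.

We allow an arbitrary energy weight in place of $(e,0)$, and use the layers as test objects for complexes of tilting modules. They count exactly the summands that lie away from the walls. To treat a module along a wall, we place it at the end of a resolution of an induced module and splice that resolution with its dual. The wall module then disappears, while the cohomology stays small. The outcome is a recursion from height $n$ to height about $2n/p$.

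Some ingredients are borrowed. The layers with arbitrary energy weight are the reduced standard modules of \cite{CPS}. The exact sequences of Proposition \ref{seq} are instances of the Rickard complexes of Chuang--Rouquier \cite{CR}. Separating the summands of a tilting complex according to their support was suggested by the work of Achar--Hardesty \cite{AH}.

\medskip
\noindent{\it 1.4.} Section 2 fixes notation and recalls facts on tilting complexes and translation functors. In Section 3 we define the energy size of a complex, compare it with the true size (Proposition \ref{compare}), and develop the doubling method (Proposition \ref{double}). Section 4 counts and resolves the wall modules (Propositions \ref{count} and \ref{end}), and then proves the growth theorem and its corollaries.

\section{Some notation and earlier results}

\noindent{\it 2.1. Tilting modules.} Let $k$ be an algebraically closed field of characteristic $p\ge3$. Let $G=SL_3$, with natural module $V$ and first Frobenius kernel $G_1$. Modules are rational and finite dimensional, and $M^{[1]}$ is the Frobenius twist of $M$. We write $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$, $T(\lambda)$ for the simple, Weyl, induced and indecomposable tilting modules of highest weight $\lambda$. The contravariant duality $M\mapsto{}^\tau M$ fixes $L(\lambda)$ and $T(\lambda)$.

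A dominant weight is written $\lambda=(a,b)$ in terms of fundamental weights. It is {\it restricted} if $a,b<p$. Its {\it height} is $|\lambda|=a+b=\langle\lambda,\theta^\vee\rangle$, where $\theta$ is the highest root. Put $\rho=(1,1)$ and $\St=\nabla((p-1)\rho)$. Twisting by the graph automorphism interchanges $(a,b)$ and $(b,a)$.

Let $\Pi_n$ be the set of dominant weights of height at most $n$. It is finite and saturated. Let $\cC_n$ be the category of modules whose composition factors have highest weights in $\Pi_n$.

We call $T(a,b)$ {\it interior} if $a,b\ge p-1$, and a {\it wall module} otherwise. A direct sum of interior modules is also called interior.

\begin{lemm}[{\cite{Do}; \cite[II.3.19, II.E.7--9]{Ja}; \cite{BNPS} for (4) when $p=3$}]\label{tilt}
\

$(1)$ A tensor product of tilting modules is tilting, and $T(\lambda+\mu)$ is a summand of $T(\lambda)\otimes T(\mu)$.

$(2)$ $\St\otimes\nabla(\nu)^{[1]}\cong\nabla((p-1)\rho+p\nu)$ and $\St\otimes T(\nu)^{[1]}\cong T((p-1)\rho+p\nu)$.

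$(3)$ A tilting module is interior if and only if it is injective over $G_1$. Hence its tensor product with any tilting module is again interior.

$(4)$ For restricted $\gamma$, the module $Q(\gamma)=T(2(p-1)\rho+w_0\gamma)$ is the injective hull of $L(\gamma)$ over $G_1$. The indecomposable interior modules are, without repetition,
\[
I(\gamma,\nu):=Q(\gamma)\otimes T(\nu)^{[1]}\cong T(2(p-1)\rho+w_0\gamma+p\nu),
\]
with $\gamma$ restricted and $\nu$ dominant.
\end{lemm}

In particular, $\dim Q(\gamma)\le p^8$. For $a<p$, the module $S^aV=\nabla(a,0)$ is a summand of $V^{\otimes a}$, hence tilting. So (1) gives
\begin{equation}\label{small}
\dim T(\lambda)\le p^4\qquad\text{for restricted }\lambda.
\end{equation}
Also $\nabla(\lambda)=T(\lambda)$ for $|\lambda|\le p-2$, by the linkage principle.

\medskip
\noindent{\it 2.2. Minimal tilting complexes.} Let $\cD$ be the bounded derived category of $G$-modules. It contains $\cD_n=D^b(\cC_n)$ as a full subcategory, and $\cD_n$ is equivalent to the bounded homotopy category of tilting modules in $\cC_n$ (see \cite[II.A, II.E]{Ja}, \cite{Gr}). Put $\Hom^\bullet(M,M')=\bigoplus_j\Hom_{\cD}(M,M'[j])$; this space is finite dimensional.

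A complex of tilting modules is {\it minimal} if no component of its differential between indecomposable summands is an isomorphism. Each $M\in\cD$ is represented by a minimal complex $C(M)$, unique up to isomorphism. Every bounded tilting complex representing $M$ is the sum of $C(M)$ and of shifts of complexes $T\xrightarrow{\sim}T$ (see \cite{Gr}). Set
\begin{gather*}
m_\lambda(M)=\text{the multiplicity of $T(\lambda)$ in }\textstyle\bigoplus_iC^i(M),\\
\|M\|=\sum_i\dim C^i(M),\qquad
w(M)=\sum_{T(\lambda)\text{ a wall module}}m_\lambda(M).
\end{gather*}
These functions are additive on direct sums. They are also {\it subadditive}: they are invariant under shifts, and the value at one vertex of a distinguished triangle is at most the sum of the values at the other two. This is seen by forming mapping cones. Moreover $\|M\otimes T\|\le\|M\|\dim T$ for $T$ tilting.

The quantity we shall bound is
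\[
\sigma(n)=\max_{\lambda\in\Pi_n}\|\nabla(\lambda)\|.
\]
A maximal highest weight among the summands of a minimal complex survives in its cohomology. Hence $T(\lambda)$ occurs in $C(\nabla(\lambda))$, and $\dim T(\lambda)\le\sigma(|\lambda|)$.

\begin{lemm}\label{test}
Let $N\ge0$ and $\mu\in\Pi_N$. There is an object $S_\mu\in\cD_N$ with the following properties.

$(1)$ For $\nu\in\Pi_N$, the space $\Hom^\bullet(S_\mu,T(\nu))$ is $k$ in degree $0$ if $\nu=\mu$, and is zero otherwise.

$(2)$ $S_\mu$ is obtained by successive cones from shifts of the $\Delta(\nu)$, $\nu\in\Pi_N$, where $\Delta(\nu)$ is used $m_\mu(\nabla(\nu))$ times.
\end{lemm}

\begin{proof}
(1) Put $\mathbb T=\bigoplus_{\nu\in\Pi_N}T(\nu)$. By Ringel duality \cite{Ri}, $\RHom(-,\mathbb T)$ is an anti-equivalence from $\cD_N$ to the bounded derived category of $\End(\mathbb T)$-modules. Take for $S_\mu$ the preimage of the simple module labelled by $\mu$.

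(2) A non-invertible endomorphism of $T(\mu)$ is nilpotent, so it acts by zero on the line $\Hom(S_\mu,T(\mu))$. Thus $\Hom(S_\mu,-)$ kills the differential of every minimal complex in $\cC_N$, and $\dim\Hom^\bullet(S_\mu,\nabla(\nu))=m_\mu(\nabla(\nu))$.

It remains to see that any $S\in\cD_N$ is built from shifts of Weyl modules, with $\Delta(\nu)$ used $\dim\Hom^\bullet(S,\nabla(\nu))$ times. Choose a saturated set $\pi$ containing the highest weights of the composition factors of $H^\bullet(S)$, and a maximal $\nu\in\pi$. The cone of
\[
\RHom(\Delta(\nu),S)\otimes\Delta(\nu)\longrightarrow S
\]
belongs to the smaller set $\pi\setminus\{\nu\}$, so it has no maps to shifts of $\nabla(\nu)$. Since $\dim\Hom^\bullet(\Delta(\nu),\nabla(\nu'))=\delta_{\nu\nu'}$, the assertion follows by induction on $\#\pi$.
\end{proof}

\noindent{\it 2.3. Translation functors.} These are conveniently written for $GL_3$. Restriction identifies the $GL_3$-modules of a fixed degree with a direct factor of the category of $G$-modules, so the notions above apply to them as well.

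For integers $x_1>x_2>x_3$, let $\nabla[x]$ and $T[x]$ be the $GL_3$-modules of highest weight $x-(2,1,0)$. As a $G$-module,
\[
\nabla[x]=\nabla(x_1-x_2-1,\ x_2-x_3-1).
\]
Put $\nabla[x]=0$ if two entries of $x$ coincide, and let $\ep_1,\ep_2,\ep_3$ be the standard basis of $\mathbb Z^3$. Tensoring by $\det$ adds $1$ to each entry.

The {\it content} of $x$ is the multiset of its entries modulo $p$. By the linkage principle, modules decompose according to content. On modules of a given content, let $f_i$ be the summand of $V\otimes-$ that changes one residue $i$ into $i+1$. Let $e_i$ be the summand of $V^*\otimes-$ that changes one $i+1$ into $i$. These functors are exact, and they preserve tilting modules and interior modules.

\begin{lemm}[{\cite[II.7]{Ja}, \cite[\S7.5]{CR}}]\label{trans}
\

$(1)$ $f_i\nabla[x]$ has a filtration with factors $\nabla[x+\ep_j]$, where $x_j\equiv i$. Likewise $e_i\nabla[x]$ has a filtration with factors $\nabla[x-\ep_j]$, where $x_j\equiv i+1$.

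$(2)$ On characters of modules whose content contains $i$ exactly $s$ times and $i+1$ exactly $t$ times, $e_if_i-f_ie_i$ is multiplication by $s-t$.

$(3)$ For $1\le i\le p-2$, the functor $f_i$ is an equivalence from content $\{0,0,i\}$ to content $\{0,0,i+1\}$, with inverse $e_i$. If $x_j\equiv i$, it sends $\nabla[x]$ to $\nabla[x+\ep_j]$ and $T[x]$ to $T[x+\ep_j]$.
\end{lemm}

\noindent{\it 2.4. Convention.} Until the proof of Theorem \ref{main}, we fix integers $r\ge1$ and $0\le n\le p^{r+2}$, and put
\[
N=\lfloor 2n/p\rfloor.
\]
The objects $S_\mu$ are those attached to this $N$. We write $A\ll B$ if $A\le p^{cr^2}B$ for an absolute constant $c$. Thus any fixed polynomial in $p$ and $n$ is $\ll1$.

\section{Energy layers and the size of tilting complexes}

\noindent{\it 3.1. Energy layers.} The divided power $\Delta(s,0)$ has a basis of monomials $x^{(\alpha)}$ with $|\alpha|=s$. Filtering it by the energy degree $e=\sum_j\lfloor\alpha_j/p\rfloor$, as in \cite{GH}, gives layers $L(\gamma)\otimes\Delta(e,0)^{[1]}$ with $\gamma$ restricted. The modules in the following definition have a similar form.

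\begin{defi}
For $\gamma$ restricted and $\nu,\mu\in\Pi_N$, put
\[
\Lambda(\gamma,\nu)=L(\gamma)\otimes\Delta(\nu)^{[1]},\qquad
K(\gamma,\mu)=L(\gamma)\otimes S_\mu^{[1]}.
\]
We call $\Lambda(\gamma,\nu)$ an {\it energy layer} of energy $|\nu|$. The {\it energy size} of $M\in\cD$ is
\[
\psi(M)=\sum_{\gamma}\sum_{\mu\in\Pi_N}\dim I(\gamma,\mu)\cdot\dim\Hom^\bullet(K(\gamma,\mu),M).
\]
\end{defi}

The function $\psi$ is subadditive, and additive on direct sums. We first show that it is small on modules of small dimension.

\begin{lemm}\label{ext}
If $M,M'\in\cC_{p^{r+4}}$, then $\dim\Hom^\bullet(M',M)\ll\dim M\dim M'$.
\end{lemm}

\begin{proof}
Let $B$ be the negative Borel subgroup and $U$ its unipotent radical. By \cite[II.4.7]{Ja},
\[
\Hom^\bullet(M',M)=H^\bullet(B,M'^*\otimes M).
\]
Filtering by one-dimensional $B$-modules, it suffices to bound the dimension of $H^\bullet(B,\eta)=H^\bullet(U,k)_{-\eta}$ for each weight $\eta$ of $M'^*\otimes M$. Such a weight satisfies $|\langle\eta,\theta^\vee\rangle|<p^{r+5}$.

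The group $U$ has a central series whose factors are the three root subgroups. By the Hochschild--Serre spectral sequence, the weight multiplicities of $H^\bullet(U,k)$ are at most those of $\bigotimes_{\alpha>0}H^\bullet(U_{-\alpha},k)$. By \cite[I.4.27]{Ja}, $H^\bullet(U_{-\alpha},k)$ is the tensor product of an exterior algebra on generators of weights $p^i\alpha$ $(i\ge0)$ and a polynomial algebra on generators of weights $p^i\alpha$ $(i\ge1)$.

Since $\langle\alpha,\theta^\vee\rangle\ge1$, a monomial of weight $-\eta$ involves only the generators with $i<r+5$. There are at most $6(r+5)$ of these, and each has exponent less than $p^{r+5}$. So there are at most $p^{6(r+5)^2}$ such monomials.
\end{proof}

\begin{prop}\label{psi}
For every module $M\in\cC_{2n}$, one has $\psi(M)\ll\sigma(N)\dim M$.
\end{prop}

\begin{proof}
The functor $L(\gamma)\otimes(-)^{[1]}$ is exact. Hence Lemma \ref{test} (2) gives
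\[
\dim\Hom^\bullet(K(\gamma,\mu),M)\le\sum_{\nu\in\Pi_N}m_\mu(\nabla(\nu))\dim\Hom^\bullet(\Lambda(\gamma,\nu),M).
\]
Multiply by $\dim I(\gamma,\mu)\le p^8\dim T(\mu)$ and sum over $\gamma$ and $\mu$. As $\sum_\mu m_\mu(\nabla(\nu))\dim T(\mu)=\|\nabla(\nu)\|$, we obtain
\[
\psi(M)\le p^8\sum_\gamma\sum_{\nu\in\Pi_N}\|\nabla(\nu)\|\,\dim\Hom^\bullet(\Lambda(\gamma,\nu),M).
\]
The number of layers and their dimensions are $\ll1$, and they lie in $\cC_{2n+2p}\subseteq\cC_{p^{r+4}}$. Now apply Lemma \ref{ext}.
\end{proof}

\noindent{\it 3.2. Energy size and true size.} The next result says that $\psi$ counts the interior summands of a minimal complex, up to an error caused by the wall summands.

\begin{prop}\label{compare}
Let $M\in\cD_{2n}$, and let $W_1,\dots,W_t$ be the wall summands of $C(M)$, listed with multiplicity, so that $t=w(M)$.

$(1)$ If $t=0$, then $\|M\|=\psi(M)$.

$(2)$ In general, $\|M\|\le\psi(M)+\sum_{s=1}^t\bigl(3\psi(W_s)+\dim W_s\bigr)$.
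\end{prop}

\begin{proof}
An interior summand $I(\gamma',\nu)$ of $C(M)$ has height at most $2n$. So $p|\nu|\le2n$, that is, $\nu\in\Pi_N$.

The right adjoint of $L(\gamma)\otimes(-)^{[1]}$ is $\Hom_{G_1}(L(\gamma),-)$, with the Frobenius twist removed. By Lemma \ref{tilt} (4), $I(\gamma',\nu)$ is acyclic for this functor. Its image is $T(\nu)$ if $\gamma'=\gamma$, and is zero otherwise. Lemma \ref{test} (1) now yields
\begin{equation}\label{dual}
\Hom^\bullet(K(\gamma,\mu),I(\gamma',\nu))=
\begin{cases}k\text{ in degree }0,&(\gamma',\nu)=(\gamma,\mu),\\0,&\text{otherwise.}\end{cases}
\end{equation}
As in Lemma \ref{test}, non-isomorphisms between these indecomposable modules induce zero on the spaces \eqref{dual}.

Fix $K=K(\gamma,\mu)$, and let $m$ be the multiplicity of $I(\gamma,\mu)$ in $C(M)$. Consider the finite spectral sequence
\[
E_1^{ij}=\Hom_{\cD}(K,C^i(M)[j])\ \Longrightarrow\ \Hom_{\cD}(K,M[i+j]).
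\]
By \eqref{dual}, the interior summands contribute a subspace of dimension $m$ to the row $j=0$, and nothing to the other rows. By minimality, the component of $d_1$ from this subspace to itself is zero.

(1) If there are no wall summands, all differentials vanish. So $\dim\Hom^\bullet(K,M)=m$. Multiply by $\dim I(\gamma,\mu)$ and sum.

(2) Let the wall summands contribute dimension $b_0$ to row $0$ and dimension $b_1$ to the other rows. Row $0$ of $E_1$ has dimension $m+b_0$, and $d_1$ has rank at most $2b_0$ on it. Hence row $0$ of $E_2$ has dimension at least $m-3b_0$. Every later differential joins two different rows, so row $0$ loses at most $b_1$ further dimensions. Therefore
\[
m\le\dim\Hom^\bullet(K,M)+3\sum_s\dim\Hom^\bullet(K,W_s).
\]
Multiply by $\dim I(\gamma,\mu)$, sum over $\gamma$ and $\mu$, and add the dimensions of the wall summands.
\end{proof}

\noindent{\it 3.3. The doubling method.} To use Proposition \ref{compare} (2), we need to bound the wall modules themselves. This can be done whenever they stand at the far end of a resolution.

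\begin{prop}\label{double}
Let $M\in\cC_{2n}$ be a module and $a$ an integer. Assume that $C^i(M)=0$ for $i<-a$, and that $C^i(M)$ is interior for $i>-a$. Then every summand $W$ of $C^{-a}(M)$ satisfies
\[
\psi(W)+\dim W\ll\sigma(N)\dim M.
\]
\end{prop}

\begin{proof}
Let $C=C(M)[-a]$. It has the form $C^0\xrightarrow{d}C^1\to C^2\to\cdots$, with $C^i$ interior for $i\ge1$. Put $J=\sum_{i\ge1}\dim C^i$.

Choose an isomorphism $\phi:{}^\tau C^0\to C^0$, and form the chain map
\[
C\longrightarrow C^0\xrightarrow{\ \phi^{-1}\ }{}^\tau C^0\longrightarrow{}^\tau C.
\]
Here the first arrow is the projection to the lowest term, and the last is the inclusion of the highest term. In the mapping cone, cancel the component $\phi^{-1}$ by Gaussian elimination. Up to signs, what remains is
\[
Y:\qquad\cdots\longrightarrow{}^\tau C^2\longrightarrow{}^\tau C^1
\xrightarrow{\ d\,\circ\,\phi\,\circ\,{}^\tau d\ }C^1\longrightarrow C^2\longrightarrow\cdots.
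\]
The middle map factors through $d$, which lies in the radical of the category of tilting modules. So $Y$ is minimal, and all its terms are interior. By Proposition \ref{compare} (1) and subadditivity,
\[
2J=\|Y\|=\psi(Y)\le\psi(M)+\psi({}^\tau M).
\]
Proposition \ref{psi} gives $J\ll\sigma(N)\dim M$.

The kernel of $d$ is a cohomology module of $C$, so it is $M$ or $0$. Hence $\dim C^0\le J+\dim M$. The subcomplex $C^{\ge1}$ is minimal and interior, so $\psi(C^{\ge1})=J$. The triangle $C^{\ge1}\to C\to C^0$ then gives $\psi(C^0)\le\psi(M)+J$. Both estimates pass to the summands of $C^0$.
\end{proof}

\section{Wall modules and the growth of tilting characters}

\noindent{\it 4.1. Moving along a wall.} On $GL_3$-modules of content $\{0,0,1\}$, define the exact functor
\[
\Theta=e_0\circ(\det\otimes-)\circ f_{p-2}\circ\cdots\circ f_1.
\]
The content changes first to $\{0,0,p-1\}$, then to $\{0,1,1\}$, and finally back to $\{0,0,1\}$.

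\begin{lemm}\label{theta}
$\Theta$ sends interior modules to interior modules. It sends a wall module to the direct sum of one wall module and an interior module. In particular, $w(\Theta M)\le w(M)$.
\end{lemm}

\begin{proof}
The equivalences of Lemma \ref{trans} (3) and their inverses preserve interior modules. So they send wall modules to wall modules, as does $\det\otimes-$. It remains to treat $e=e_0$ on content $\{0,1,1\}$. Write $f=f_0$.

Every tilting module of content $\{i,i,i\}$ is interior, and tilting modules are determined by their characters. Let $T$ and $T'$ be tilting of contents $\{0,1,1\}$ and $\{0,0,1\}$ respectively. By Lemma \ref{trans} (2),
\[
feT\cong T\oplus efT,\qquad efT'\cong T'\oplus feT'.
\]
Here $fT$ has content $\{1,1,1\}$ and $eT'$ has content $\{0,0,0\}$. So both $efT$ and $feT'$ are interior.

The second formula shows that $fT'$ is not interior if $T'$ is a wall module. If $T$ is a wall module, the first formula shows that $feT$ has exactly one wall summand. Hence $eT$ has exactly one wall summand.
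\end{proof}

For $a\ge0$ and $u\ge1$, put
\[
M_{a,u}=\nabla[\,p(a+u)+1,\ pu,\ 0\,].
\]
As a $G$-module, this is $\nabla(pa,\,pu-1)$.

\begin{prop}\label{seq}
$(1)$ $M_{0,u}\cong\Theta\,\nabla[\,pu,\ p(u-1)+1,\ 0\,]$.

$(2)$ For $a\ge1$ and $c=(p(a+u),pu,0)$, there is an exact sequence
\[
0\longrightarrow\Theta M_{a-1,u}\longrightarrow f_0\nabla[c]\longrightarrow M_{a,u}\longrightarrow0.
\]
\end{prop}

\begin{proof}
(1) By Lemma \ref{trans} (3), the right-hand side is $e_0\nabla[pu+1,pu,1]$. Its factors are $\nabla[pu+1,pu,0]=M_{0,u}$ and $\nabla[pu,pu,1]=0$.

(2) Similarly, $\Theta M_{a-1,u}=e_0\nabla[c+\ep_2+\ep_3]$. Let $V'\subset V$ be the plane with weights $\ep_2,\ep_3$, and let $P\subset GL_3$ be its stabilizer. Let $E$ be the $P$-module induced from the weight $c-(2,1,0)$ of the negative Borel subgroup, so that $\ind_P^{GL_3}E=\nabla[c]$.

Since $V'^*\otimes\det V'\cong V'$, there are exact sequences of $P$-modules
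\begin{gather*}
0\to V'\otimes E\to V\otimes E\to k_{\ep_1}\otimes E\to0,\\
0\to k_{-\ep_1}\otimes\det V'\otimes E\to V^*\otimes\det V'\otimes E\to V'\otimes E\to0.
\end{gather*}
Consecutive entries of $c$ differ by at least $p\ge3$. So every term here is filtered by $P$-modules induced from dominant weights of $GL_3$. By Kempf's vanishing theorem, induction to $GL_3$ keeps both sequences exact. With $Z=\ind_P^{GL_3}(V'\otimes E)$, the tensor identity gives
\begin{gather*}
0\to Z\to V\otimes\nabla[c]\to\nabla[c+\ep_1]\to0,\\
0\to\nabla[c-\ep_1+\ep_2+\ep_3]\to V^*\otimes\nabla[c+\ep_2+\ep_3]\to Z\to0.
\end{gather*}
In the first sequence, $V\otimes\nabla[c]=f_0\nabla[c]$ and $\nabla[c+\ep_1]=M_{a,u}$. In particular, $Z$ has content $\{0,0,1\}$. The left term of the second sequence has the different content $\{-1,1,1\}$. Taking components of content $\{0,0,1\}$, we obtain $Z\cong e_0\nabla[c+\ep_2+\ep_3]$.
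\end{proof}

\noindent{\it 4.2. The number of wall summands.} Call a dominant weight {\it singular} if at least two entries of the corresponding triple $x$ are congruent modulo $p$, and {\it regular} otherwise.

\begin{prop}\label{count}
$(1)$ If all three entries of $c$ are congruent, then $w(\nabla[c])=w(V\otimes\nabla[c])=0$.

$(2)$ If exactly two entries of $x$ are congruent, and they differ by $pu$, then $w(\nabla[x])\le u$.

In particular, $w(\nabla(\lambda))\le|\lambda|+2$ for every singular $\lambda$.
\end{prop}

\begin{proof}
(1) All terms of $C(\nabla[c])$ have content $\{i,i,i\}$, so they are interior. They stay interior after tensoring with $V$.

(2) Three operations preserve both $w(\nabla[x])$ and $u$. The first is tensoring by a power of $\det$. The second is the graph automorphism, which replaces $x$ by $(-x_3,-x_2,-x_1)$ up to a common shift. The third is moving the remaining entry without meeting the residue of the congruent pair, by Lemma \ref{trans} (3). We use these operations freely and argue by induction on $u$.

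\smallskip
Case (i): $x_1\equiv x_3$. If $u=1$, the highest weight has height $p-2$. Then $\nabla[x]$ is indecomposable tilting, and $w\le1$.

If $u\ge2$, one of $x_1-x_2$ and $x_2-x_3$ exceeds $p$, and by symmetry we may assume that the second does. Thus we may take $x=c+\ep_2$, where $c_1>c_2>c_3$ are multiples of $p$. The module $f_0\nabla[c]$ has a filtration with the three factors $\nabla[c+\ep_j]$. By (1), subadditivity and the induction hypothesis,
\[
w(\nabla[x])\le w(\nabla[c+\ep_1])+w(\nabla[c+\ep_3])
\le\frac{c_2-c_3}p+\frac{c_1-c_2}p=u.
\]

Case (ii): the congruent entries are adjacent. We may assume that $\nabla[x]=M_{a,u}$ for some $a\ge0$. By (1), Lemma \ref{theta} and Proposition \ref{seq},
\[
w(M_{a,u})\le w(M_{a-1,u})\le\cdots\le w(M_{0,u})\le w\bigl(\nabla[pu,p(u-1)+1,0]\bigr).
\]
The last number is at most $u$ by Case (i).
\end{proof}

\noindent{\it 4.3. Resolutions that end at a wall module.} We now take $u=1$ and keep track of cohomological degrees.

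\begin{prop}\label{end}
$(1)$ The complex $C(M_{a,1})$ vanishes in degrees less than $-a$. It has exactly one wall summand $T_a$, and this summand lies in degree $-a$.

$(2)$ $T_{2b}\cong T(0,(b+1)p-1)$ as a $G$-module, for every $b\ge0$.
\end{prop}

\begin{proof}
(1) For $m\ge1$ we have the exact Koszul complex
\[
0\to\Lambda^3V\otimes S^{m-3}V\to\Lambda^2V\otimes S^{m-2}V\to V\otimes S^{m-1}V\to S^mV\to0,
\]
where negative symmetric powers are zero. It is dual to the divided power de Rham complex of \cite[\S4]{GH} at $q=1$. The modules $\Lambda^jV$ are tilting. So, by induction on $m$, the module $S^mV$ is represented by a tilting complex in degrees $[-m,0]$.

For $a\ge1$ and $c=(p(a+1),p,0)$, Lemma \ref{tilt} (2) gives $\nabla[c]=\St\otimes(S^{a-1}V)^{[1]}$. Hence $f_0\nabla[c]$ is represented by an interior complex $R$ in degrees $[-(a-1),0]$.

We proceed by induction on $a$. The module $M_{0,1}=S^{p-1}V^*=T(0,p-1)$ is a wall module. For $a\ge1$, Proposition \ref{seq} (2) shows that $M_{a,1}$ is represented by the cone of a chain map $\Theta C(M_{a-1,1})\to R$. This cone vanishes in degrees less than $-a$. By Lemma \ref{theta}, its only wall summand is the wall summand of $\Theta T_{a-1}$, in degree $-a$. Being the only one, it cannot cancel when we pass to the minimal complex.

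(2) We have $T_0=T[p+1,p,0]$. Suppose that $T_{2b}=T[y+1,y,0]$ with $y=(b+1)p$. Then $\Theta T_{2b}=e_0T[y+p,y+1,1]$. The highest weight of $V^*\otimes T[y+p,y+1,1]$ corresponds to $(y+p,y+1,0)$, which has content $\{0,0,1\}$. So $T[y+p,y+1,0]$ is a summand of $\Theta T_{2b}$. It is the wall module $T(p-2,y)$, hence it equals $T_{2b+1}$.

In the same way, $\Theta T_{2b+1}=e_0T[y+p+1,y+p,1]$ contains the wall module $T[y+p+1,y+p,0]$. This is therefore $T_{2b+2}$.
\end{proof}

For example, let $p=3$ and $a=2$. The construction gives the resolution
\[
0\to T(0,5)\to T(4,3)\to T(6,2)\to\nabla(6,2)\to0,
\]
whose terms have dimensions $24$, $162$, $243$ and $105$. Its double is the interior complex
\[
T(6,2)\to T(4,3)\to T(4,3)\to T(6,2),
\]
whose only cohomology modules are $\Delta(6,2)$ and $\nabla(6,2)$.

\begin{prop}\label{wall}
Every wall module $W\in\cC_n$ satisfies $\psi(W)+\dim W\ll\sigma(N)$.
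\end{prop}

\begin{proof}
It suffices to find a module $M\in\cC_{2n}$ with $\dim M\ll1$ to which Proposition \ref{double} applies, with $W$ as a summand of the lowest term. The graph automorphism preserves these requirements. So we may assume that $W=T(i,h)$ with $i\le p-2$.

If $h<p-1$, take $M=W$ and use \eqref{small}. Otherwise write $h=(b+1)p-1+j$ with $b\ge0$ and $0\le j<p$, and put
\[
M=M_{2b,1}\otimes T(i,j).
\]
Its highest weight has height $2bp+p-1+i+j\le2(i+h)\le2n$. By Weyl's dimension formula and \eqref{small}, $\dim M\ll1$.

The tilting complex $C(M_{2b,1})\otimes T(i,j)$ represents $M$. By Proposition \ref{end} and Lemma \ref{tilt}, it vanishes in degrees less than $-2b$, is interior in degrees greater than $-2b$, and contains $W$ in degree $-2b$. Its wall summands all lie in one degree, so none of them cancels. Hence $C(M)$ has the same three properties.
\end{proof}

\noindent{\it 4.4. The growth theorem.} We can now combine the estimates.

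\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every prime $p\ge3$, every integer $r\ge1$ and every dominant weight $\lambda$ of $SL_3$ with $|\lambda|\le p^r$,
\[
\dim T(\lambda)\le\|\nabla(\lambda)\|\le p^{Cr^3}.
\]
\end{theorem}

\begin{proof}
(I) {\it Singular weights.} Let $n\le p^{r+2}$, and let $\mu\in\Pi_n$ be singular. By Proposition \ref{count}, $C(\nabla(\mu))$ has at most $n+2$ wall summands, and they lie in $\cC_n$. Apply Proposition \ref{compare} (2), and bound its terms by Propositions \ref{psi} and \ref{wall}. Since $\dim\nabla(\mu)\ll1$, we get
\begin{equation}\label{sing}
\|\nabla(\mu)\|\ll\sigma(\lfloor2n/p\rfloor).
\end{equation}

(II) {\it Regular weights.} Let $m\le p^{r+1}$, and let $\lambda\in\Pi_m$ be regular. If $\lambda$ lies in the lowest alcove, then $\|\nabla(\lambda)\|=\dim\nabla(\lambda)\le p^4$.

Otherwise, reflection in some wall of the alcove of $\lambda$ gives a dominant regular weight $\lambda'<\lambda$. As $p\ge3$, there is a weight $\mu$ in the relative interior of that wall. It is dominant and singular, with $|\mu|\le m+p$. By \cite[II.7.19]{Ja}, translation out of the wall gives an exact sequence
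\[
0\to\nabla(\lambda')\to Z\to\nabla(\lambda)\to0.
\]
Here $Z$ is a summand of $\nabla(\mu)\otimes T(\eta)$, where $\eta$ is the dominant Weyl group conjugate of $\lambda-\mu$ (see \cite[II.7.6]{Ja}). This $\eta$ is restricted, because $\mu$ lies in the closure of the alcove of $\lambda$. Hence
\[
\|\nabla(\lambda)\|\le\|\nabla(\lambda')\|+p^4\|\nabla(\mu)\|.
\]
After at most $\#\Pi_m\ll1$ such steps we reach the lowest alcove. Use \eqref{sing} with $n=m+p$, both for these $\mu$ and for the singular weights of $\Pi_m$. We obtain an absolute constant $c$ such that
\begin{equation}\label{rec}
\sigma(m)\le p^{cr^2}\,\sigma(\lfloor2m/p\rfloor+2)\qquad\text{for all }m\le p^{r+1}.
\end{equation}

(III) {\it Iteration.} Put $m_0=p^r$ and $m_{j+1}=\lfloor2m_j/p\rfloor+2$. By induction, $m_j\le(2/p)^jp^r+6$. In particular $m_j\le p^{r+1}$, so \eqref{rec} applies at every step. As $(p/2)^3\ge p$, we have $m_{3r}\le7$. Therefore
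\[
\sigma(p^r)\le p^{3cr^3}\sigma(7).
\]
For $p\ge11$, every $\nabla(\lambda)$ with $|\lambda|\le7$ is tilting, so $\sigma(7)$ does not depend on $p$. Only three odd primes remain, and thus $\sigma(7)$ is bounded by an absolute constant. The theorem follows.
\end{proof}

\noindent{\it 4.5. Decomposition numbers and tensor powers.} For $|\lambda|<p$, the module $T(a,b)$ is a summand of $S^aV\otimes S^bV^*$. For $|\lambda|\ge p$, we may take $r\le2\log_p|\lambda|$ in Theorem \ref{main}. So there is an absolute constant $C'$ with
\begin{equation}\label{qp}
\dim T(\lambda)\le\exp\bigl(C'\log^3(|\lambda|+2)\bigr)\qquad\text{for all $\lambda$ and all $p\ge3$}.
\end{equation}

\begin{coro}\label{sym}
Let $p\ge3$, and let $\mu$ be a partition of $d$ with at most three parts. Then
\[
[S^\mu:D^\lambda]\le\exp\bigl(C'\log^3(d+2)\bigr)
\]
for all $\lambda$. The composition length of $S^\mu$ is at most $(d+1)^2$ times this bound. In particular, Conjecture \ref{conj} is false for every odd prime.
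\end{coro}

\begin{proof}
If $D^\lambda$ occurs in $S^\mu$, then $\lambda$ dominates $\mu$. So $\lambda$ has at most three parts, and there are at most $(d+1)^2$ such partitions. The corresponding weight of $SL_3$ has height $\lambda_1-\lambda_3\le d$. Now apply Theorem \ref{DE} and \eqref{qp}.

A $p$-core with at most three parts has size at most $6(p-1)$. So $d\le pw+6(p-1)$ if $\mu$ has weight $w$. For fixed $p$, the bound is thus $\exp(O(\log^3(w+2)))$, which is less than $c^w$ for any $c>1$ and all large $w$.
\end{proof}

\begin{coro}
Let $\Gamma$ be any group, and let $M$ be a three-dimensional $k\Gamma$-module, where $\operatorname{char}k\ge3$. Then every indecomposable summand of $M^{\otimes d}$ has dimension at most $\exp\bigl(C'\log^3(d+2)\bigr)$.
\end{coro}

\begin{proof}
As a $GL(M)$-module, $M^{\otimes d}$ is a sum of modules $T(\lambda)$ of height at most $d$. By the Krull--Schmidt theorem, an indecomposable $k\Gamma$-summand is a summand of one of them. Apply \eqref{qp}.
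\end{proof}

\begin{remark}
Theorem \ref{main} excludes any character rule for $SL_3$ that produces exponential growth in odd characteristic, but it does not supply a rule. We do not claim that the exponent $r^3$ is optimal, and we do not know whether $\dim T(\lambda)$ is bounded by a polynomial in $|\lambda|$ for fixed $p$. The hypothesis $p\ge3$ is essential to the argument. A wall module of height $n$ is reached from an induced module of height about $2n$, whose energy is about $2n/p$, and for $p=2$ this is no reduction. That case, and groups of higher rank, are not treated here.
\end{remark}

\end{document}
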